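\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mytheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\mgn}{M_{g,n}}
\newcommand{\tor}{(\mathbb{C}^\star)^m}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{A converse to Mikhalkin's approximation theorem}
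\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular tropical curves are limits of amoebas of algebraic curves, by a theorem of Mikhalkin. We prove the converse for general tropical curves, in every genus and every dimension. To each cubic graph we attach finitely many linear relations between edge lengths, independent of the degree. When none of them holds, a tropical morphism is realisable if and only if it is regular in its affine span. The proof rests on a dimension theorem for the periods of imaginary normalised differentials that is uniform in the residues. For $g\geqslant 2$ and $m<n$, we also show that algebraic amoebas are dense among the harmonic amoebas of genus $g$ with $n$ punctures in $\R^m$ exactly when $mg\leqslant 3g-3+n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

Which tropical curves in $\R^m$ come from algebraic curves in $\tor$? A tropical curve of genus $g$ is \emph{regular} if its cycles impose $mg$ independent conditions on its edge lengths, and \emph{superabundant} otherwise. Mikhalkin's approximation theorem \cite[Theorem 1]{Mik} states that regular curves are realisable, see also \cite{Nis, CFPU}. Lang \cite{Lang} gave a proof based on the harmonic amoebas of Krichever \cite{Kri}. He also showed that every morphism on a simple tropical curve is a limit of harmonic amoebas, whether or not it is regular. This convergence is studied further in \cite{Ich}.

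Much less is known in the superabundant case. In genus one, the answer is the well-spacedness condition of Speyer \cite{Spe}, in the form given by Ranganathan, Santos-Parker and Wise \cite{RSW}. For trivalent curves it asks for coincidences between the lengths of certain paths. Obstructions in higher genus were found by Katz \cite{Katz} and Nishinou \cite{Nis}. This suggests that a superabundant curve spanning $\R^m$ can be realisable only because of a coincidence among its edge lengths. We prove that this is so, and that for each graph a finite list of coincidences accounts for all degrees at once.

We then turn to a second question raised by Lang's work: when are the harmonic amoebas used in his approximation themselves limits of algebraic ones?

\subsection{Main results}

\subsubsection{Realisability on general tropical curves.}$\,$\medskip

We use the terminology of \cite{Lang}. A \emph{cubic graph} $G$ is a connected trivalent graph with leaves. If it has genus $g$ and $n$ leaves, its set $E$ of bounded edges has
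\[ d:=3g-3+n=\dim \mgn \]
elements. A \emph{simple tropical curve} is a pair $C=(G,\ell)$ with $\ell\in\R_{>0}^E$. A \emph{harmonic morphism} $\pi:C\to\R^m$ is a proper balanced map that is affine on edges and leaves. It is a \emph{tropical morphism} if its slopes are integer vectors. The slopes of the leaves are the columns of an $m\times n$ matrix $R$, the \emph{residue matrix} of $\pi$.

Punctured Riemann surfaces $S_t\in\mgn$ \emph{converge to} $C$ if they have pair of pants decompositions dual to $G$ in which the geodesic dual to $e\in E$ has hyperbolic length equivalent to $2\pi^2/(\ell_e\log t)$ as $t\to\infty$. The parameter $t$ may run through a sequence.

\begin{definition}\label{def:real}
A tropical morphism $\pi:C\to\R^m$ with residue matrix $R$ is \emph{realisable} if there are surfaces $S_t$ converging to $C$ and algebraic maps $\phi_t:S_t\to\tor$ such that $d\log\phi_t$ has residues $R$.
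\end{definition}

Write $\A=(\log|z_1|,\dots,\log|z_m|)$. In the situation of the definition, the maps $\frac{1}{\log t}\A\circ\phi_t$ converge to $\pi$ up to translation, by \cite[Theorem 1]{Lang}. We say that $\pi$ is \emph{regular in its span} if it is regular as a morphism to the affine span of $\pi(C)$. This is a rank condition on an explicit integer matrix, see Section \ref{sec:flows}.

\begin{mytheorem}\label{thm:main}
For any cubic graph $G$, there is a finite union $\mathcal H_G\subset\R^E$ of rational linear hyperplanes with the following property. For every $\ell\in\R_{>0}^E\setminus\mathcal H_G$ and every $m$, a tropical morphism $\pi:(G,\ell)\to\R^m$ is realisable if and only if it is regular in its span.
\end{mytheorem}

The ``if'' part is Mikhalkin's theorem, and the ``only if'' part is new. The essential point is that $\mathcal H_G$ is finite. If $\ell$ is rational, every integer residue matrix without zero columns has a multiple that defines a tropical morphism on $(G,\ell)$. So each rational point outside $\mathcal H_G$ carries infinitely many morphisms, and the theorem decides all of them. An exceptional set that grew with the degree could contain every rational point.

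\begin{corollary}\label{cor:girth}
Suppose that $\ell\notin\mathcal H_G$ and that $\pi$ is realisable, with a span of dimension $k$. Then every subgraph of $G$ of genus $h\geqslant1$ has more than $kh$ bounded edges. In particular, $k$ is smaller than the girth of $G$.
\end{corollary}

\subsubsection{Level sets of periods.}$\,$\medskip

Let $\cR_m$ be the space of real $m\times n$ matrices whose columns add up to zero. For $S\in\mgn$ and $R\in\cR_m$, there is a unique $m$-tuple $\omega_R$ of differentials with at worst simple poles at the punctures, residues $R$ and purely imaginary periods. These are the \emph{imaginary normalised differentials}. The map $\A_R=\Re\int\omega_R$ from $S$ to $\R^m$ is the \emph{harmonic amoeba map}. The periods of $\omega_R$, divided by $2\pi i$, define a real-analytic map
\[ \Pi_R:\cT\to\R^{2g\times m} \]
on the Teichm\"uller space $\cT$ of $\mgn$. Its level sets are complex analytic and are cut out by $mg$ equations. For integer $R$, the integer level sets parametrise algebraic curves in $\tor$. They are known as higher double ramification loci.

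\begin{mytheorem}\label{thm:level}
Let $g\geqslant1$ and $n\geqslant 2$. There is a proper closed algebraic subset $Z_{g,n}\subset\mgn$ such that the following holds for every $m$ and every $R\in\cR_m$ of rank $m$. If the Jacobian is not constant along an irreducible component of a level set of $\Pi_R$, then this component has complex codimension $mg$ or maps into $Z_{g,n}$.
\end{mytheorem}

The level sets for $m=1$ were studied by Grushevsky and Krichever \cite{GK}, whose results are used in \cite{Lang}.

\subsubsection{Approximation with unbounded degree.}$\,$\medskip

Call a pair $(S,R)\in\mgn\times\cR_m$ \emph{algebraic} if, for some $c>0$, all periods of $c\,\omega_R$ on the punctured surface $S$ lie in $2\pi i\bZ$. Then $\A_R=\frac1c\A\circ\phi$ for an algebraic map $\phi:S\to\tor$. For $m<n$, let $\cR_m^\circ\subset\cR_m$ be the dense open set of matrices in which any $m$ columns are independent.

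\begin{mytheorem}\label{thm:threshold}
Let $g\geqslant2$ and $1\leqslant m<n$.

-- a) If $mg\leqslant 3g-3+n$, the algebraic pairs are dense in $\mgn\times\cR_m$.

-- b) If $mg>3g-3+n$, they are nowhere dense. More precisely, for any compact set $K\subset\cR_m^\circ$, the surfaces $S$ such that $(S,R)$ is algebraic for some $R\in K$ are not Zariski dense in $\mgn$.
\end{mytheorem}

\begin{corollary}\label{cor:approx}
Under the assumptions of a), every harmonic morphism to $\R^m$ on a simple tropical curve of genus $g$ with $n$ leaves is a limit of rescaled amoebas of algebraic curves of genus $g$ with $n$ punctures.
\end{corollary}

The inequality in a) always holds for $m=3$ and $n\geqslant4$. For space curves, superabundance is therefore an obstruction when the degree is fixed, as in Theorem \ref{thm:main}, but not when only the topological type is fixed.

\subsection{Techniques and perspectives}

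Theorem \ref{thm:main} concerns integer residues, but its proof needs real ones. The integer matrices form an infinite discrete set, whereas all harmonic amoebas form a single definable family, and this is the source of the finiteness. Theorem \ref{thm:level} is deduced from Gao's Ax--Schanuel theorem \cite{Gao1} by an argument familiar from the geometric part of the Zilber--Pink conjecture, compare \cite{HP,Gao2}. Next, we attach obstruction series to a superabundant morphism. If one of them is nonzero, realisability forces a tie between two of its monomials, as in genus one. If they all vanish, we obtain a level set of excess dimension, and Theorem \ref{thm:level} applies.

The map $\Pi_R$ is a Betti map in the sense of Andr\'e, Corvaja and Zannier \cite{ACZ}. For Theorem \ref{thm:threshold} a), we compute its generic rank by combining their monodromy argument with a lemma going back to Petri. General criteria for the rank with rational $R$ are given in \cite{Gao2}.

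Part b) is a case of the Zilber--Pink conjecture, and we include it to show that a) is sharp. For $m=n-1$ it follows from the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. For smaller $m$, the non-degeneracy hypothesis of \cite{Ge,BCGT} fails, because one can forget a puncture. Our proof localises the height argument of Habegger \cite{Hab} and Ge \cite{Ge} near a real matrix, and then follows the strategy of Pila and Zannier \cite{PZ}. We have not been able to consult the recent preprint \cite{OAI} on the Zilber--Pink conjecture. It may well contain b), and we claim no priority for that part.

Our proof does not make the hyperplanes of $\mathcal H_G$ explicit. It would be useful to bound their coefficients, and to treat vertices of higher valence.

\section{Prerequisites}

\subsection{Imaginary normalised differentials and their periods}\label{sec:periods}

A point $x\in\cT$ gives a compact curve $\bar S$, punctures $p_1,\dots,p_n$, and loops $a_j,b_j$ avoiding the punctures and forming a symplectic basis of $H_1(\bar S,\bZ)$. Let $v_1,\dots,v_g$ be the holomorphic differentials dual to the $a_j$, and let $\tau$ be their period matrix. Let $\zeta$ be the $g\times n$ matrix with entries $\int_{p_n}^{p_i}v_j$, and put $z=\zeta R^\top$.

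For $a\in\bC^{g\times m}$, denote by $\omega^a$ the $m$-tuple of differentials with residues $R$ and $a$-periods $2\pi i\,a$. By the reciprocity law, its $b$-periods are $2\pi i(z+\tau a)$. Hence $\Pi_R(x)$ is the unique pair of real matrices $(a,b)$ such that
\begin{equation}\label{eq:betti}
z(x)+\tau(x)\,a=b.
\end{equation}
For constant $(a,b)$, this is the equation of a level set.

Write $K$ for the canonical divisor of $\bar S$ and $P=p_1+\dots+p_n$. To an $m$-tuple $\omega$ in $H^0(K+P)$ we associate the multiplication map
\[ \mu_\omega:H^0(K)^m\to H^0(2K+P),\qquad \eta\mapsto\textstyle\sum_k\omega_k\eta_k. \]
Let $D(x,a)=dz+d\tau\cdot a$. It is a complex linear map from $T_x\cT$ to $\bC^{g\times m}$.

\begin{lemma}\label{lem:rauch}
The maps $D(x,a)$ and $\mu_{\omega^a}$ have the same rank. If $(a,b)=\Pi_R(x)$, the real rank of $d\Pi_R$ at $x$ is twice this rank.
\end{lemma}

\begin{proof}
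The cotangent space of $\cT$ is $H^0(2K+P)$. Deform $x$ by a Beltrami differential $\nu$ supported away from the punctures, keeping residues and $a$-periods fixed. By Rauch's formula \cite{Rau}, the derivative of $\int_{b_j}\omega^a_k$ is a fixed nonzero multiple of $\int\nu\,\omega^a_kv_j$. So $D(x,a)$ is proportional to the transpose of $\mu_{\omega^a}$. Differentiating \eqref{eq:betti} gives $D=db-\tau\,da$, and $(a,b)\mapsto b-\tau a$ is an isomorphism of real vector spaces.
\end{proof}

\subsection{Tropical curves and flows}\label{sec:flows}

Orient the edges of $G$ and choose a spanning tree. The remaining edges $e_1,\dots,e_g$ determine fundamental cycles $\rho_1,\dots,\rho_g$, which we view as functions $E\to\{0,\pm1\}$. A \emph{flow} $w$ assigns a vector $w_e\in\R^m$ to each oriented edge and leaf, subject to balancing at the vertices. It defines a linear map
\[ A_w:\R^E\to\R^{g\times m},\qquad \ell\mapsto\Big(\sum_{e\in E}\rho_j(e)\,\ell_e\,w_e\Big)_{1\leqslant j\leqslant g}. \]
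The slopes of a harmonic morphism on $(G,\ell)$ form a flow with $A_w\ell=0$. This flow is determined by $R$ and depends linearly on it \cite[\S2.5]{Lang}. Therefore the span of the morphism has dimension $\rk R$. The morphism is regular if $\rk A_w=mg$, and regular in its span if $\rk A_w=g\rk R$.

\subsection{Plumbing coordinates}

For each vertex of $G$, take a sphere with three marked points. At each marked point, use a M\"obius coordinate that sends this point to $0$ and the other two to $1$ and $\infty$. For each $e\in E$, glue the two corresponding coordinates by $x_ex'_e=q_e$. For $q$ in a small polydisc $\Delta^E$, this gives an orbifold chart of $\overline M_{g,n}$ at the stable curve dual to $G$. The geodesic dual to $e$ has length equivalent to $2\pi^2/\log(1/|q_e|)$, see \cite{Wol}. Hence $S_t$ converges to $(G,\ell)$ if and only if it has coordinates $q_t$ with
\begin{equation}\label{eq:conv}
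\frac{\log|q_{t,e}|}{\log t}\longrightarrow-\ell_e\qquad\text{for all } e\in E.
\end{equation}
In this chart, we take for $a_j$ the vanishing cycle of $e_j$, and for $b_j$ a lift of $\rho_j$. A flow $w$ determines a unique $m$-tuple $\omega_w(q)$ of differentials with periods $2\pi i\,w$ around the necks and the punctures. We choose orientations so that the residue matrices of $w$ and $\omega_w(q)$ agree.

\begin{lemma}\label{lem:plumb}
The $b$-periods of $\omega_w(q)$ are
\[ A_w\log q+F_w(q), \]
where $F_w$ is holomorphic on $\Delta^E$, is linear in $w$, and satisfies $\Re F_w(0)=0$.
\end{lemma}

\begin{proof}
This expansion is classical, see for instance \cite{HN}. The tuple $\omega_w$ is a holomorphic section of the relative dualising sheaf over $\Delta^E$. On a neck it equals $f(x_e,x_e')\,dx_e/x_e$ with $f$ holomorphic. Its integral across the neck is therefore $w_e\log q_e$ plus a holomorphic function of $q$, and the integrals outside the necks are holomorphic.

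The value $F_w(0)$ is a sum of regularised integrals between marked points of the spheres. On a sphere marked at $0,1,\infty$, the real part of $\omega_w(0)$ has a primitive $c_0\log|x|+c_1\log|x-1|$. At each marked point, this primitive has no constant term in the chosen coordinate. Hence $\Re F_w(0)=0$.
\end{proof}

\begin{lemma}\label{lem:series}
Let $\cV$ be a finite-dimensional space of convergent power series in $q$. There is a finite union $\mathcal H(\cV)\subset\R^E$ of rational linear hyperplanes with the following property. If $q_t$ satisfies \eqref{eq:conv} with $\ell\in\R^E_{>0}\setminus\mathcal H(\cV)$, and if $\Phi\in\cV$ is nonzero, then $\Phi(q_t)\neq0$ for large $t$.
\end{lemma}

\begin{proof}
Order the exponents componentwise. By Dickson's lemma, any set of exponents has finitely many minimal elements. We claim that the minimal exponents of all nonzero $\Phi\in\cV$ lie in one finite set $N$. Let $N_0$ be the set of minimal elements of the union of the supports. If the coefficients of $\Phi$ on $N_0$ are all nonzero, its set of minimal exponents is $N_0$. The other $\Phi$ lie in finitely many proper subspaces of $\cV$, and the claim follows by induction on $\dim\cV$.

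Take the hyperplanes $\langle\alpha-\alpha',\ell\rangle=0$ for distinct $\alpha,\alpha'\in N$. A nonzero $\Phi$ is a finite sum $\sum q^\alpha u_\alpha(q)$ over its minimal exponents, with $u_\alpha(0)\neq0$. For $\ell$ off the hyperplanes, one term dominates the others along $q_t$.
\end{proof}

\subsection{The universal Jacobian}\label{sec:jac}

Let $g\geqslant1$. Let $M$ be an irreducible fine moduli space of $n$-pointed curves with a level structure. It is a finite cover of $\mgn$, defined over a number field. Let $J\to M$ be the Jacobian and let $\xi_i=[p_i-p_n]$. An integer matrix $Q\in\cR_k$ gives a section $Q\xi$ of $J^k$. The tuple $(\xi_1,\dots,\xi_{n-1})$ defines a quasi-finite map $\xi:M\to\fA$, where $\fA$ is the $(n-1)$-st fibre power of the universal abelian variety. The pair $(\tau,\zeta)$ is a lift of $\xi$ to the universal cover of $\fA$.

The word \emph{definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$, which has analytic cell decomposition \cite{DM}. The uniformisation of $\fA$ is definable on a fundamental set \cite{PS}. We can therefore cover $M$ by finitely many definable open sets, called \emph{charts}, each carrying a definable branch of $(\tau,\zeta)$. On a chart we have $\Pi_R=BR^\top$, where the map $B$ to $\R^{2g\times n}$ is analytic, definable and bounded.

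\begin{lemma}\label{lem:baire}
A definable subset of $M$ that is contained in a countable union of proper closed subvarieties is not Zariski dense.
\end{lemma}

\begin{proof}
It is a finite union of connected analytic cells. By Baire's theorem, one of the subvarieties contains an open part of a given cell, and hence the whole cell.
\end{proof}

A subvariety of $\fA$ is \emph{bi-algebraic} if a component of its preimage in the universal cover is algebraic. Such a subvariety lies over a weakly special subvariety of the moduli space of abelian varieties. Over a finite cover of that base, it is a translate of an abelian subscheme by a torsion section and by a constant section of the isotrivial part. This description and the next theorem are in \cite{Gao1}.

\begin{theorem}[Gao]\label{thm:AS}
Let $F$ be an irreducible germ of complex analytic set in a chart, and let $\fB$ be the smallest bi-algebraic subvariety of $\fA$ containing $\xi(F)$. Then the Zariski closure of $\{(\tau(s),\zeta(s),s)\mid s\in F\}$ has dimension at least $\dim\fB+\dim F$.
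\end{theorem}

Let $\Sigma\subset M$ be the set of points $s$ at which one of the following holds:

-- the Jacobian $J_s$ is not Hodge generic;

-- $Q\xi(s)=0$ for some nonzero integer matrix $Q$;

-- for some integer matrix $Q\in\cR_k$, the rank of the differential of $Q\xi:\bar S^n\to J_s^k$ at $(p_1,\dots,p_n)$ is smaller than its maximum over $M$.

The monodromy of $M$ is Zariski dense in the symplectic group, and no nonzero $Q\xi$ vanishes identically. Hence $\Sigma$ is a countable union of proper closed subvarieties.

\begin{lemma}\label{lem:bialg}
In Theorem \ref{thm:AS}, suppose that the Zariski closure of $F$ is not contained in $\Sigma$. If $\tau$ is not constant on $F$, then $\fB=\fA$. If $\tau$ is constant on $F$, then $\fB$ is a translate of an abelian subvariety of $J_s^{n-1}$ defined by an integer matrix.
\end{lemma}

\begin{proof}
The variety $\fB$ contains $\xi(s)$ for some $s\notin\Sigma$. The symplectic group is almost simple, so a weakly special subvariety through the Hodge generic point $J_s$ is a point or the whole moduli space. In both cases the endomorphism ring is $\bZ$, so abelian subschemes are defined by integer matrices. In the second case there is no isotrivial part. Then $\fB\neq\fA$ would give a relation $Q\xi(s)=0$, which is excluded.
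\end{proof}

\section{Realisability of tropical curves}

\subsection{Level sets of excess dimension}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $X\subset M$ be the set of points $s$ with the following property. For some $m<n$ and some $R\in\cR_m$ of rank $m$, the germ $F$ at $s$ of the level set of $\Pi_R$ is a manifold of complex dimension greater than $d-mg$, and $\tau$ is not constant on $F$. This condition does not depend on the marking. Since $R$ ranges over a semialgebraic set and $\Pi_R=BR^\top$ on each chart, the set $X$ is definable.

We claim that $X\subset\Sigma$. Let $s\in X\setminus\Sigma$, with germ $F$. By Theorem \ref{thm:AS} and Lemma \ref{lem:bialg}, the Zariski closure of the graph of $(\tau,\zeta)$ over $F$ has dimension at least $\dim\fA+\dim F$. On the other hand, $(\tau,\zeta)$ satisfies $\zeta R^\top+\tau a=b$ on $F$, with constant $a$ and $b$. As $R$ has rank $m$, these equations define an algebraic variety of dimension $\dim\fA-mg$. The graph lies in the product of this variety with $M$. Therefore
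\[ \dim\fA+\dim F\leqslant \dim\fA-mg+d, \]
which contradicts the definition of $X$. The claim is proved.

By Lemma \ref{lem:baire}, the Zariski closure of $X$ is a proper subset of $M$. Let $Z_{g,n}$ be its image in $\mgn$. Every component of a level set has codimension at most $mg$, by \eqref{eq:betti}. If the codimension is smaller and $\tau$ is not constant, a dense open part of the component maps into $X$. The whole component then maps into $Z_{g,n}$.
\end{proof}

\subsection{Obstructions}

Fix a cubic graph $G$ with $g\geqslant1$ and $n\geqslant2$. Let $\cV_1$ be the span of the entries of $F_w(q)-F_w(0)$, for all flows $w$ and all $m$. Each coordinate of a flow is a scalar flow, and the scalar flows form a space of dimension $g+n-1$. Hence $\cV_1$ is finite-dimensional. Choose also a nonzero convergent series that vanishes on the preimage of $Z_{g,n}$ near $0\in\Delta^E$. It exists because the closure of $Z_{g,n}$ in $\overline M_{g,n}$ is a proper algebraic subset. Let $\cV_2$ be the line it spans, and define
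\[ \mathcal H_G:=\mathcal H(\cV_1)\cup\mathcal H(\cV_2). \]

\begin{definition}
A flow $w$ is \emph{unobstructed} if $F_w(q)-F_w(0)$ lies in $(\im A_w)\otimes\bC$ for all $q$.
\end{definition}

Let $\pi$ be a tropical morphism on $(G,\ell)$ with flow $w$, realised by maps $\phi_t$ on surfaces with coordinates $q_t$. The differentials $d\log\phi_t$ are imaginary normalised. Their periods around the necks lie in $2\pi i\bZ^m$, and they converge to $2\pi i\,w$ by \cite[Theorem 3]{Lang}. For large $t$, we thus have $d\log\phi_t=\omega_w(q_t)$, and
\begin{equation}\label{eq:integral}
A_w\log q_t+F_w(q_t)\in 2\pi i\,\bZ^{g\times m}.
\end{equation}

\begin{proposition}\label{prop:unobs}
If $\pi$ is realisable and $\ell\notin\mathcal H(\cV_1)$, then $w$ is unobstructed.
\end{proposition}

\begin{proof}
Let $\lambda$ be a linear form on $\R^{g\times m}$ with integer coefficients that vanishes on $\im A_w$. By \eqref{eq:integral}, the numbers $\lambda(F_w(q_t))$ lie in $2\pi i\bZ$. They converge to $\lambda(F_w(0))$, so they are eventually equal to it. The series $\lambda(F_w-F_w(0))\in\cV_1$ then vanishes at $q_t$ for large $t$, and it is zero by Lemma \ref{lem:series}. Since $A_w$ is an integer matrix, such forms $\lambda$ span the annihilator of $\im A_w$.
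\end{proof}

\begin{proposition}\label{prop:excess}
Suppose that $\pi$ is realisable and that $w$ is unobstructed. For large $t$, the level set of $\Pi_R$ through $q_t$ is smooth at $q_t$, of codimension $\rk A_w$, and $\tau$ is not constant on it near $q_t$.
\end{proposition}

\begin{proof}
Use the coordinates $u=\log q$. The residues and the $a$-periods determine the flow. So the level set is a fibre of the map
\[ \Psi(u)=A_wu+F_w(e^u)-F_w(0). \]
This map takes values in $(\im A_w)\otimes\bC$, and its differential is $A_w+O(|q|)$. For small $q$, it is therefore a submersion to that space. This gives the smoothness and the codimension. It also shows that the tangent space of the level set at $q_t$ converges to $(\ker A_w)\otimes\bC$. Since $A_w\ell=0$, there are tangent vectors $\ell_t$ converging to $\ell$.

Lemma \ref{lem:plumb}, applied to the scalar flow $\rho_1$, gives
\[ 2\pi i\,d\tau_{11}=\sum_e\rho_1(e)^2\,du_e+O(|q|). \]
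Hence $2\pi i\,d\tau_{11}(\ell_t)$ converges to the length of the cycle $\rho_1$, which is positive.
\end{proof}

\subsection{The converse theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a change of coordinates in $\mathrm{GL}_m(\bZ)$, the slopes of $\pi$ span $\R^k\times\{0\}$. The last $m-k$ coordinates of any realisation have no zeros or poles, so they are constant. We may thus assume that $\rk R=m\geqslant 1$, and in particular that $n\geqslant2$. For $g=0$, every morphism is regular and realisable, so we assume $g\geqslant1$.

Suppose that $\ell\notin\mathcal H_G$ and that $\pi$ is realisable. By Proposition \ref{prop:unobs}, the flow $w$ is unobstructed. Since $\ell\notin\mathcal H(\cV_2)$, Lemma \ref{lem:series} shows that $S_t\notin Z_{g,n}$ for large $t$. By Proposition \ref{prop:excess}, the component of the level set through $S_t$ has codimension $\rk A_w$, and its Jacobian is not constant. Theorem \ref{thm:level} then gives $\rk A_w=mg$. So $\pi$ is regular.

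For completeness, we recall why regularity is sufficient. Let $A'$ be a right inverse of $A_w$. For large $t$, the map
\[ u\mapsto -A'F_w\big(e^{u-\ell\log t}\big) \]
is a contraction of the closed unit ball centred at $-A'F_w(0)$. Let $u_t$ be its fixed point and put $q_t=e^{u_t-\ell\log t}$. Then \eqref{eq:conv} holds, and the $b$-periods of $\omega_w(q_t)$ vanish because $A_w\ell=0$. Its periods around the necks and the punctures lie in $2\pi i\bZ^m$. Hence $\phi_t=\exp\int\omega_w(q_t)$ realises $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
By Theorem \ref{thm:main}, the cycles of the subgraph impose $kh$ independent linear conditions on the lengths of its edges. These conditions have a nonzero solution, given by $\ell$.
\end{proof}

\section{Approximation of harmonic amoebas}

From now on, $g\geqslant2$ and $1\leqslant m<n$. We will use Rado's theorem \cite{Rad} twice. It states that for nonempty subsets $X_1,\dots,X_n$ of a finite-dimensional vector space, the largest rank of a family of vectors $x_i\in X_i$ is
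\begin{equation}\label{eq:rado}
\min_{I\subset\{1,\dots,n\}}\Big(\rk\textstyle\bigcup_{i\in I}X_i+n-|I|\Big).
\end{equation}

\subsection{The rank of the period map}

\begin{lemma}\label{lem:petri}
Let $\bar S$ be non-hyperelliptic or of genus $2$. For a general $j$-tuple $\alpha$ of holomorphic differentials, let $\kappa_j=\dim\ker\mu_\alpha$. Then $\kappa_1=0$, $\kappa_2=1$, and $\kappa_j=jg-(3g-3)$ for $j\geqslant3$. In particular, the sequence $\kappa_j$ is strictly increasing.
\end{lemma}

\begin{proof}
The value $\kappa_2=1$ follows from the base-point-free pencil trick \cite[Ch.~III]{ACGH}. It remains to find a triple $\alpha$ for which $\mu_\alpha$ maps onto $H^0(2K)$. Let $N$ be a general effective divisor of degree $g-2$. By the general position theorem, $H^0(K-N)$ is a pencil $\langle\alpha_1,\alpha_2\rangle$ with base divisor exactly $N$. By the pencil trick, its product with $H^0(K)$ has dimension $2g-h^0(N)=2g-1$. This product is therefore $H^0(2K-N)$. The points of $N$ impose independent conditions on $H^0(K)$, so any $\alpha_3$ with no zero on $N$ completes the triple.
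\end{proof}

\begin{lemma}\label{lem:one}
For $R\in\cR^\circ_m$, there are $x\in\cT$ and $a\in\bC^{g\times m}$ such that $D(x,a)$ has rank $\min(mg,d)$.
\end{lemma}

\begin{proof}
Take $\bar S$ as above and a general $m$-tuple $\alpha$. Let $r_1,\dots,r_n$ be the columns of $R$. Let $X_i$ be the set of linear forms $\eta\mapsto\langle r_i,\eta(p)\rangle$ on $\ker\mu_\alpha$, where $p\in\bar S$ and any trivialisation of $K$ at $p$ is used.

If $|I|\geqslant m$, the $r_i$ with $i\in I$ span $\R^m$, so $\bigcup_{i\in I}X_i$ has rank $\kappa_m$. Let now $|I|=j<m$. The common kernel of the forms consists of the $\eta\in\ker\mu_\alpha$ with values in the orthogonal of these $r_i$. It is the kernel of the multiplication map of $m-j$ general differentials. The rank is thus $\kappa_m-\kappa_{m-j}\geqslant j$. By \eqref{eq:rado}, there are points $p_1,\dots,p_n$ such that the conditions
\begin{equation}\label{eq:cond}
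\langle r_i,\eta(p_i)\rangle=0,\qquad 1\leqslant i\leqslant n,
\end{equation}
have rank $\min(\kappa_m,n)$ on $\ker\mu_\alpha$. This is an open property, so we can take the points distinct.

Let $\omega$ be any tuple with residues $R$ at these points. For $\varepsilon\neq0$, the tuple $\omega+\alpha/\varepsilon$ also has residues $R$. The kernel of its multiplication map satisfies \eqref{eq:cond}, as one sees from the polar parts. As $\varepsilon\to0$, any limit of these kernels lies in $\ker\mu_\alpha$. For small $\varepsilon$, the kernel therefore has dimension at most $\max(0,\kappa_m-n)$. This number is $0$ for $m\leqslant2$ and $\max(0,mg-d)$ for $m\geqslant3$. We conclude by Lemma \ref{lem:rauch}.
\end{proof}

The differentials just constructed need not be imaginary normalised. The next argument removes this difficulty.

\begin{proposition}\label{prop:rank}
For $R\in\cR^\circ_m$, the map $\Pi_R$ has rank $2\min(mg,d)$ on a dense open subset of $\cT$.
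\end{proposition}

\begin{proof}
As $\cT$ is connected and $\Pi_R$ is real-analytic, it suffices to find one such point. Suppose that there is none. Let $\delta(x,a)$ be the exterior power of $D(x,a)$ of order $\min(mg,d)$. It is holomorphic in $x$ and polynomial in $a$. For $x,y\in\cT$, put
\[ a(x,y)=-\big(\tau(x)-\overline{\tau(y)}\big)^{-1}\big(z(x)-\overline{z(y)}\big). \]
The inverse exists because the matrix is symmetric with positive definite imaginary part. By \eqref{eq:betti}, $a(x,x)$ is the first component of $\Pi_R(x)$. By Lemma \ref{lem:rauch}, $\delta(x,a(x,y))$ then vanishes on the diagonal. It is holomorphic in $x$ and antiholomorphic in $y$, so it vanishes identically.

Fix $x$, and obtain $y$ from $x$ by moving the punctures along loops in $\bar S$. Then $\tau(y)=\tau(x)$, and we can arrange that $z(y)=z(x)+NR^\top$ for any $N\in\bZ^{g\times n}$. Since $R$ has rank $m$, the resulting matrices $a(x,y)$ are Zariski dense in $\bC^{g\times m}$. So $\delta(x,a)=0$ for all $x$ and $a$, contrary to Lemma \ref{lem:one}.
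\end{proof}

\subsection{Density}

\begin{proof}[Proof of Theorem \ref{thm:threshold} a)]
Given a pair $(x,R)$, choose a rational matrix $R'\in\cR_m^\circ$ close to $R$. By Proposition \ref{prop:rank}, the map $\Pi_{R'}$ is a submersion at points arbitrarily close to $x$. So it takes a rational value at some $x'$ close to $x$. The pair $(x',R')$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:approx}]
Let $R$ be the residue matrix of the morphism, and let $S_t$ converge to the tropical curve. By \cite[Theorem 1]{Lang}, the maps $\frac1{\log t}\A_R$ on $S_t$ converge to the morphism. Here convergence refers to the images of the pairs of pants and of their boundaries, in Hausdorff distance on compact sets. Harmonic morphisms are proper, so no column of $R$ is zero. For fixed $t$, these images therefore depend continuously on the pair $(S_t,R)$. It suffices to replace this pair by a close enough algebraic pair.
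\end{proof}

\subsection{Non-density}

In this last section, we assume that $mg>d$. By Abel's theorem, if $(s,R)$ is algebraic, then a positive multiple of $R$ is an integer matrix that kills $\xi(s)$. We bound first the height and then the degree of such points $s\in M$.

Let $H$ be an ample line bundle on a projective compactification of $M$, with height $h\geqslant1$. Let $\hat h$ be the fibrewise N\'eron--Tate height on $J$. For $s\in M(\Qb)$, put $\hat h_R(s)=\sum_k\hat h\big(\sum_iR_{ki}\xi_i(s)\big)$. This is a quadratic form in $R\in\cR_m$.

\begin{lemma}\label{lem:height}
Every $R_0\in\cR_m^\circ$ has a neighbourhood $\Omega$ with the following property. On some dense Zariski open subset of $M$, the algebraic points $s$ such that $\hat h_R(s)=0$ for some $R\in\Omega$ have bounded height.
\end{lemma}

\begin{proof}
We use the following results of Yuan and Zhang \cite[\S\S5.2--5.4, 6.1--6.2]{YZ}. For rational $R$, the function $\hat h_R$ is the height of a nef adelic $\mathbb Q$-line bundle on $M$, which is quadratic in $R$. Its curvature $\beta_R$ is a fixed multiple of $\sum da_{jk}\wedge db_{jk}$, where $(a,b)=\Pi_R$. This form is semipositive, and it is positive where $\Pi_R$ is an immersion. The geometric part $L_R$ of the bundle satisfies $L_R^d\geqslant\int_M\beta_R^d$. Finally, if $\varepsilon>0$ is rational and $L_R^d>d\,\varepsilon\,L_R^{d-1}\cdot H$, then $L_R-\varepsilon H$ is big, and $\hat h_R-\varepsilon h$ is bounded below on a dense Zariski open set.

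By Proposition \ref{prop:rank}, the map $\Pi_{R_0}$ is an immersion somewhere. Hence $L_R^d$ is bounded below by a positive constant for rational $R$ near $R_0$. The number $L_R^{d-1}\cdot H$ is a polynomial in $R$. So a single $\varepsilon>0$ works for all rational $R$ near $R_0$.

The comparison of canonical and Weil heights in families gives $\hat h(\xi_i)=O(h)$. Hence $|\hat h_R-\hat h_{R'}|\leqslant\varepsilon h/2$ for all $R,R'$ in a small neighbourhood $\Omega$ of $R_0$. Fix a rational $R'\in\Omega$. On a dense Zariski open set we have $\hat h_{R'}\geqslant\varepsilon h-c$ for some constant $c$. On that set, $\hat h_R\geqslant\varepsilon h/2-c$ for all $R\in\Omega$.
\end{proof}

\begin{lemma}\label{lem:arcs}
Let $t\mapsto(s(t),R(t))$ be a real-analytic arc, with $s(t)$ in a chart and $R(t)\in\cR^\circ_m$. Suppose that $s(t)$ is not constant, and that $R(t)$ and $\Pi_{R(t)}(s(t))$ are semialgebraic functions of $t$. Then the Zariski closure $Y$ of the arc $s(t)$ is contained in $\Sigma$.
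\end{lemma}

\begin{proof}
Suppose not, and extend the arc to a small complex disc. By \eqref{eq:betti}, the matrix $\zeta$ satisfies the linear equations $\zeta R(t)^\top=b(t)-\tau a(t)$. Their coefficients are algebraic over $\bC(t,\tau)$.

Assume first that $\tau$ is not constant. The functions $(t,\tau,\zeta,s)$ have transcendence degree at most $1+\dim\fA-mg+d$. By Theorem \ref{thm:AS} and Lemma \ref{lem:bialg}, this degree is at least $\dim\fA+1$. This contradicts $mg>d$.

Assume now that $\tau$ is constant, so that $Y\subset\bar S^n$ for a fixed curve $\bar S$. Let $Q$ be the integer matrix defining $\fB$ in Lemma \ref{lem:bialg}. Let $r$ be the generic rank of the rows of $R(t)$ modulo the rows of $Q$. The same count gives
\[ \dim\fB+1\leqslant1+\dim\fB-gr+\dim Y, \]
that is, $gr\leqslant\dim Y$.

Now $Y$ lies in a fibre of $Q\xi$. Let $Q_i$ be the columns of $Q$, and let $v(p)\in\bC^g$ lift the canonical map. The image of the differential of $Q\xi$ is spanned by the vectors $Q_i\otimes v(p_i)$. At a point of $Y\setminus\Sigma$, their rank is maximal. By \eqref{eq:rado}, there is thus a set $I$ such that
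\[ \dim Y\leqslant|I|-g\rk Q_I, \]
where $Q_I$ consists of the columns indexed by $I$. The set $I$ is nonempty, since $\dim Y\geqslant1$. Restricting to these columns gives $r\geqslant\min(m,|I|)-\rk Q_I$. Altogether, we get $g\min(m,|I|)\leqslant|I|$. This is impossible, because $g\geqslant2$ and $mg>d\geqslant n$.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\varepsilon>0$, there is a proper closed algebraic subset $Z_\varepsilon\subset M$ with the following properties. It contains the non-isolated points of the locus $\{R\xi=0\}$ for every integer matrix $R\in\cR_m^\circ$. The union of these loci over all $R$ of norm at most $T$ has $O(T^\varepsilon)$ points outside $Z_\varepsilon$.
\end{lemma}

\begin{proof}
It suffices to work in one chart $U$. Consider the definable set
\[ \{(R,\nu,s)\in\cR^\circ_m\times\R^{2g\times m}\times U\mid B(s)R^\top=\nu\}. \]
A solution of $R\xi(s)=0$ gives a point of this set with $\nu$ an integer matrix of norm $O(|R|)$. Decompose the set into analytic cells, compatibly with the projection to $(R,\nu)$. Let $X_0$ be the image in $U$ of the cells whose fibres have positive dimension. By Lemma \ref{lem:arcs} with constant $(R,\nu)$, we have $X_0\subset\Sigma$. The non-isolated points in the statement lie in the closure of $X_0$.

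Each remaining cell is the graph of an analytic map $f$ from a cell $W_0$ to $U$. By the Pila--Wilkie theorem in the form \cite[Theorem 3.6]{Pil}, the integer points of $W_0$ of norm $O(T)$ lie in $O(T^\varepsilon)$ blocks $W\subset W_0$, taken from finitely many definable families. A block is a connected $C^1$ submanifold that is locally semialgebraic.

Let $X_1$ be the set of all $f(y)$, where $y$ lies in a block $W$ of these families and $d(f|_W)$ is nonzero at $y$. This set is definable. From such a point $y$ starts a semialgebraic arc in $W$, analytic away from $y$, along which $f$ is not constant. By Lemma \ref{lem:arcs}, we have $X_1\subset\Sigma$. On any block, $f$ takes finitely many values on the set where $d(f|_W)=0$. Since $W$ is connected, $f(W)$ is either a point or contained in the closure of $X_1$.

Take for $Z_\varepsilon$ the Zariski closure of $X_0\cup X_1$. It is proper by Lemma \ref{lem:baire}, and each block contributes at most one point outside it.
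\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold} b)]
Let $X\subset M$ be the set of points $s$ such that $(s,R)$ is algebraic for some $R\in K$. Cover $K$ by finitely many neighbourhoods as in Lemma \ref{lem:height}. After removing a proper closed subset of $M$, we may assume that the points of $X\cap M(\Qb)$ have bounded height.

Let $s$ be such a point, and let $\delta$ be its degree. The Faltings height of $J_s$ and the heights $\hat h(\xi_i(s))$ are bounded. By Gaudron and R\'emond \cite{GR}, over the field of definition of $s$, the number of torsion points of $J_s$ and the inverse of the least nonzero N\'eron--Tate height are bounded by a polynomial in $\delta$. By Masser \cite[Theorem A]{Mas}, the lattice $\Lambda$ of integer relations between the $\xi_i(s)$ has generators bounded polynomially in these quantities and in the $\hat h(\xi_i(s))$. So $\Lambda$ has at most $n$ generators of norm $O(\delta^\kappa)$, with $\kappa>0$ independent of $s$.

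The product of the $m\times m$ minors is a polynomial of bounded degree. It does not vanish identically on $\Lambda^m$, because $K\subset\cR_m^\circ$. So it is nonzero at a point with bounded coordinates in the generators. We obtain an integer matrix $R'\in\cR_m^\circ$ of norm $O(\delta^\kappa)$ with $R'\xi(s)=0$.

Apply Lemma \ref{lem:count} with $\varepsilon=1/(2\kappa)$. The algebraic points of $Z_\varepsilon$ and their conjugates lie in a proper closed subset $Z'$ defined over the base field. If $s\notin Z'$, all conjugates of $s$ lie outside $Z_\varepsilon$ and satisfy $R'\xi=0$. Hence $\delta=O(\delta^{1/2})$, and $\delta$ is bounded. By Northcott's theorem, there are finitely many such $s$.

Finally, each locus $\{R\xi=0\}$ is defined over $\Qb$. A point of $X$ that is not in $M(\Qb)$ is therefore non-isolated in such a locus, and lies in $Z_\varepsilon$. So $X$ is not Zariski dense. Since $\cR_m^\circ$ is open and dense in $\cR_m$, the algebraic pairs are nowhere dense.
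\end{proof}

\end{document}
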